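# Validity of the Coupled Schrödinger Equations and Freak Waves of Arbitrary Amplification in Crossing Seas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two wave trains of small steepness $\varepsilon$ that cross on deep water, using the full three-dimensional Euler equations. We prove that the two-dimensional coupled nonlinear Schrödinger equations describe exact solutions with uniform error $O(\varepsilon^2)$ up to the time $T/\varepsilon^2$. Every crossing angle is allowed, the envelopes need not decay, and $T$ is arbitrary as long as the envelopes stay bounded. We then prove that, for small enough $\varepsilon$, an arbitrarily weak modulation of a uniform crossing sea can raise the crests to any prescribed multiple of their initial height. For half-angles below $35.3^\circ$ we determine, to leading order, the shortest time in which smooth periodic modulations can do so.

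PACS numbers: 47.35.-i, 92.10.Hm

Seas with two dominant directions are a much studied setting for freak waves [1]. Their envelopes are usually modeled by coupled nonlinear Schrödinger (CNLS) equations, which go back to Benney and Newell, Roskes, and Onorato *et al.* [2]. Shukla *et al.* [3] analyzed two-dimensional modulations in this model, and their simulations showed packets more than three times as high as the initial waves. The instability has also been examined by formal expansions and numerical computation [4]. Most recently, Abid *et al.* [5] corrected the dispersion relation of Ref. [3] and compared its growth rates with those computed from the Euler equations. These works do not prove that water follows the model through the nonlinear stage.

Such proofs exist for a single train. With one horizontal dimension, the Schrödinger approximation has been justified [6] and used to treat the Peregrine wave and the nonlinear Benjamin–Feir instability [7]. With two, Totz [8] justified it for one spatially decaying packet. Instability theorems for Stokes waves [9] also concern one train, and the global theory of Ref. [10] needs data that are small in an $L^2$-based norm, which excludes a uniform sea. For several interacting trains, in finite depth, the closest theorem known to us is that of Giannoulis [11]. It reaches times of order $1/\varepsilon$, whereas the instability needs times of order $1/\varepsilon^2$.

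This Letter justifies the CNLS equations of Ref. [3] on the longer time scale. It then shows that the freak waves of the model occur in the Euler equations, with the factor three replaced by any number.

We set gravity and the carrier wavenumber equal to one. The elevation $\eta$ and the surface potential $\psi$ obey [12]

$$
\eta_t=G(\eta)\psi,\qquad 
\psi_t=-\eta-\tfrac12|\nabla\psi|^2+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}, \tag{1}
$$

where $G(\eta)$ is the deep-water Dirichlet–Neumann operator. We abbreviate (1) as $U_t=F(U)$ and take $\psi$ modulo functions of time. For $0<\theta\le\pi/2$ put $c=\cos\theta$ and $s=\sin\theta$. The carriers have wavevectors $k_{A,B}=(c,\pm s)$ and phases $\vartheta_{A,B}=k_{A,B}\cdot\mathbf r-t$. The CNLS equations are

$$
\begin{aligned}
i(A_t+C_xA_x+C_yA_y)+\alpha A_{xx}+\beta A_{yy}+\gamma A_{xy}&=\varepsilon^2(\xi|A|^2+2\zeta|B|^2)A,\\
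i(B_t+C_xB_x-C_yB_y)+\alpha B_{xx}+\beta B_{yy}-\gamma B_{xy}&=\varepsilon^2(\xi|B|^2+2\zeta|A|^2)B.
\end{aligned}\tag{2}
$$

Here $(C_x,C_y)=(c,s)/2$, $\alpha=(2s^2-c^2)/8$, $\beta=(2c^2-s^2)/8$, $\gamma=-3cs/4$, $\xi=1/2$, and

$$
\zeta=\frac{c^2(2c-1)^2}{2(2-c)}+\frac{(1-c)(c^3+c^2-1)}{2}, \tag{3}
$$

which is the coefficient of Refs. [2,3] in a rearranged form.

All fields are periodic, with wavevectors in a lattice $\lambda\mathbb Z\times\mu\mathbb Z$ that contains $k_A$ and $k_B$. For a fixed $C_0$ we assume

$$
\varepsilon/C_0\le\lambda\le C_0\varepsilon,\qquad \varepsilon^2/C_0\le\mu\le C_0\varepsilon. \tag{4}
$$

If $\sin^2\theta$ is rational, we also require $\mu\ge\varepsilon/C_0$. An index $\nu\in\mathbb Z^2$ labels the envelope wavevector $(\lambda\nu_1,\mu\nu_2)$. We write $\langle k\rangle=1+|k|$ and $|D|=\sqrt{-\Delta}$, and we use the Wiener norm $\|f\|=\sum|\hat f(k)|$, which bounds $\max|f|$.

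**Theorem 1.** *Fix $\theta$ and $T$. Let $(A,B)$ solve (2) for $0\le t\le T/\varepsilon^2$, with $\|A\|+\|B\|\le C_0$. Suppose that at $t=0$ each sum $\sum_\nu\langle\nu\rangle^j(|\hat A_\nu|+|\hat B_\nu|)$, $j\ge1$, is bounded independently of $\varepsilon$. Then, for small $\varepsilon$, Eq. (1) has a smooth solution on the same time interval with*

$$
\|\eta-\varepsilon\,\mathrm{Re}\,E\|+\|\psi-\varepsilon\,\mathrm{Im}\,E\|\le C\varepsilon^2,\qquad E=Ae^{i\vartheta_A}+Be^{i\vartheta_B}. \tag{5}
$$

The uniform sea has $A=B=1$ initially, and its crest height is $2\varepsilon$. We call a solution *$\delta$-close* if, at $t=0$ and with $A=B=1$, the left side of (5) is at most $\delta\varepsilon$. Linear evolution could raise such crests only by a factor $1+O(\delta)$. Let $\theta_1=\arctan(1/\sqrt2)\approx35.3^\circ$, and put $\Gamma=\xi+2\zeta$ for $\theta<\theta_1$ and $\Gamma=\xi$ otherwise.

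**Theorem 2.** *(a) Fix $\theta$, $M>1$ and $0<\Gamma'<\Gamma$. For every small $\delta$ and all $\varepsilon<\varepsilon_0(\delta)$, Eq. (1) has a smooth $\delta$-close solution with*

$$
\max\eta(t_*)\ge2M\varepsilon\quad\text{at a time}\quad t_*\le\frac{\ln(1/\delta)}{\Gamma'\varepsilon^2}.
$$

*If $\theta<\theta_1$ and $\sin^2\theta$ is irrational, one can also have $|\eta(t_*)|\le(2+\delta)\varepsilon$ outside strips that cover any prescribed fraction of the surface.*

*(b) For $\theta<\theta_1$ this time is optimal among the solutions of Theorem 1. If initially $\|A-1\|+\|B-1\|\le\delta$ and $\varepsilon$ is small, then $\max|\eta|\le3\varepsilon$ as long as $\Gamma\varepsilon^2t\le\ln(1/\delta)-C$, where $C$ depends only on $\theta$.*

*(c) If $\alpha>0>\xi+2\zeta$, as happens above about $68^\circ$, then (a) also holds with $\Gamma=|\xi+2\zeta|$ and initial envelopes $A=B$ that depend only on $x$. For the same initial $A$ and $B=0$, the solution of Theorem 1 has $\max|\eta|\le(1+C\delta)\varepsilon$ for any fixed $T$ and small $\varepsilon$.*

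The main step is to show that an accurate approximate solution of (1) stays near an exact one. The proof uses Lannes's linearization [13], nearly Lagrangian coordinates in the spirit of Ref. [14], a modified energy [15], and a decreasing Gevrey weight [16]. The particular weight (10) below is what allows arbitrary $T$.

We first need a bound on $G$. Let $\chi(\mathbf r)=\mathbf r+\mathbf d(\mathbf r)$ be close to the identity. Put $J=\det D\chi$, $\tilde\eta=\eta\circ\chi$ and $\tilde\psi=\psi\circ\chi$, and define the symmetric operator $\tilde G\tilde\psi=J\,(G(\eta)\psi)\circ\chi$. The map $(\mathbf r,z)\mapsto(\chi,z+\tilde\eta)$ turns Laplace's equation into $\mathrm{div}[(I+Q)\nabla\phi]=0$ in $z<0$. The matrix $Q$ is an analytic function of $(\nabla\mathbf d,\nabla\tilde\eta)$ that vanishes at zero, and

$$
\tilde G\tilde\psi=e_z\cdot(I+Q)\nabla\phi\big|_{z=0},\qquad 
\nabla\phi=\sum_{n\ge0}(\mathcal TQ)^n\,\nabla e^{z|D|}\tilde\psi .
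$$

Here $\mathcal Tf=\nabla v$, where $\Delta v=-\mathrm{div}f$ and $v|_{z=0}=0$. On the horizontal mode $k$, the operator $\mathcal T$ is $-e_ze_z^{\sf T}$ plus an integral operator with kernel at most $C|k|e^{-|k||z-z'|}$. It is therefore bounded in the supremum norm in $z$, uniformly in $k$.

The term of $\tilde G$ of degree $n$ in $(\nabla\mathbf d,\nabla\tilde\eta)$ thus has a multilinear symbol bounded by $C^{n+1}|k'|$, where $k'$ is the input wavevector. Each such term is a symmetric operator, so the output wavevector $k$ may replace $k'$. The bound becomes

$$
C^{n+1}\kappa,\qquad \kappa=\min(|k|,|k'|), \tag{6}
$$

on every torus. The choice $\mathbf d=0$ gives the same bound for $G$.

In the next statement and its proof, $f=O(\varepsilon^n)$ means that $\sum e^{R|k|}|\hat f(k)|\le C_R\varepsilon^n$ for each fixed $R$ and small $\varepsilon$, uniformly for $0\le t\le T/\varepsilon^2$.

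**Proposition.** *Let $\varepsilon^2/C_0\le\lambda,\mu\le1$. Let $\eta^+=O(\varepsilon)$ have its spectrum in $\frac12\le|k|\le2$ and satisfy $\eta^+_t=-i|D|^{1/2}\eta^++O(\varepsilon^2)$. Put $\eta_1=2\,\mathrm{Re}\,\eta^+$ and $\psi_1=2|D|^{-1/2}\mathrm{Im}\,\eta^+$. Suppose that $U_a=(\eta_a,\psi_a)$ is $C^1$ in time, that $\eta_a$ has zero mean, and that*

$$
U_a=(\eta_1,\psi_1)+O(\varepsilon^2),\qquad \partial_tU_a-F(U_a)=O(\varepsilon^{20}). \tag{7}
$$

*Then, for small $\varepsilon$, Eq. (1) has a smooth solution on $[0,T/\varepsilon^2]$ with $U(0)=U_a(0)$ and $\|U-U_a\|\le C\varepsilon^{10}$.*

*Proof.* At $U_a$ define

$$
Z=\frac{G\psi_a+\nabla\eta_a\cdot\nabla\psi_a}{1+|\nabla\eta_a|^2},\qquad V=\nabla\psi_a-Z\nabla\eta_a .
$$

The derivative of $G(\eta)\psi$ with respect to $\eta$ in the direction $\rho_0$ is $-G(Z\rho_0)-\nabla\cdot(V\rho_0)$ [13]. For a variation $(\rho_0,\varphi_0+Z\rho_0)$ of $U_a$, the linearization of (1) therefore reads

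$$
\partial_t\rho_0+\nabla\cdot(V\rho_0)=G\varphi_0,\qquad 
\partial_t\varphi_0+V\cdot\nabla\varphi_0+(1+Z_t+V\cdot\nabla Z)\rho_0=0 .
$$

This identity does not require $U_a$ to be an exact solution.

Choose $\mathbf d=\nabla|D|^{-1}\eta_1$. Expanding $e^{ik\cdot\mathbf d}$ shows that $f=O(\varepsilon^n)$ implies $f\circ\chi=f+O(\varepsilon^{n+1})$. Define the errors

$$
\rho=J(\tilde\eta-\tilde\eta_a),\qquad \varphi=\tilde\psi-\tilde\psi_a-(Z\circ\chi)\rho/J .
$$

Equation (1) is equivalent to

$$
\rho_t+\nabla\cdot(W\rho)=\tilde G\varphi+R_1+f_1,\qquad 
\varphi_t+W\cdot\nabla\varphi+\mathfrak a\rho=R_2+f_2 . \tag{8}
$$

Here $\tilde G$ belongs to $\eta_a$, $f=O(\varepsilon^{20})$, $R$ is at least quadratic in the errors, and

$$
W=(D\chi)^{-1}(V\circ\chi-\mathbf d_t),\qquad \mathfrak a=J^{-1}(1+Z_t+V\cdot\nabla Z)\circ\chi .
$$

Up to $O(\varepsilon^2)$, both $V$ and $\mathbf d_t$ equal $\nabla\psi_1$, and both $Z_t$ and $J-1$ equal $-|D|\eta_1$. Hence

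$$
W=O(\varepsilon^2),\qquad \mathfrak a=1+O(\varepsilon^2). \tag{9}
$$

Every term of the first equation in (8) has zero mean, and the mean of $\varphi$ does not affect the other modes. We may thus discard $k=0$.

Write $j=k-k'$, and let $\varpi(j)$ denote any nonnegative even function with $\sum e^{R|j|}\varpi(j)\le C_R$. By (6), $\tilde G=|D|+G^{(1)}+G^{(2)}$. The symmetric operator $G^{(1)}$ is linear in $\eta_1$, and its kernel is $\hat\eta_1(j)$ times a time-independent factor bounded by $C\kappa$. The kernel of $G^{(2)}$ is bounded by $\varepsilon^2\kappa\,\varpi(j)$.

With a constant $C_*$ to be chosen, put $\sigma_0=e^{C_*T}$ and

$$
\sigma(t)=\sigma_0e^{-C_*\varepsilon^2t},\qquad b(k)=(\sigma_0^2+|k|)^{1/2}+\varepsilon|k|,\qquad w=e^{\sigma b}. \tag{10}
$$

Then $1\le\sigma\le\sigma_0$. For $\varepsilon\le1/(2\sigma_0)$,

$$
|b(k)-b(k')|\le|j|\big[(\sigma_0^2+|k'|)^{-1/2}+\varepsilon\big],\qquad \sigma|b(k)-b(k')|\le|j| . \tag{11}
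$$

In particular $w(k)/w(k')\le e^{|j|}$ and $b(k)\le\langle j\rangle b(k')$. For the rest of this proof, $C$ and $\varpi$ are independent of $C_*$, while $C'$ may depend on it.

Let $\Lambda(k)=\min(|k|^{1/2},\varepsilon^{-4})$, so that $\Lambda^{\pm1/2}\le C\varepsilon^{-2}$ on the lattice. Put

$$
u=(u_1,u_2)=w\,(\Lambda^{-1/2}\rho,\Lambda^{1/2}\varphi),\qquad \|u\|_2^2=\sum|\hat u|^2,\qquad \mathcal D=\sum b\,|\hat u|^2 .
$$

With $H=\Lambda^{-1/2}G^{(1)}\Lambda^{-1/2}$, Eq. (8) becomes

$$
u_t=\dot\sigma bu+(\Lambda u_2,-\Lambda u_1)+(wHw^{-1}u_2,0)-W\cdot\nabla u+\mathcal Ku+\mathcal R+f' . \tag{12}
$$

The terms $\mathcal R$ and $f'$ come from $R$ and $f$, and $\|f'\|_2\le C'\varepsilon^{18}$. We have $|H(k,k')|\le C(\kappa^{1/2}+\varepsilon^4\kappa)|\hat\eta_1(j)|$.

The kernel of $\mathcal K$ is at most $C\varepsilon^2\sigma b(k')\varpi(j)$. To see this, we list its contributions; conjugation by $w$ costs only $e^{|j|}$.

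- The diagonal term $|k|/\Lambda-\Lambda$ is at most $\varepsilon^4|k|$.
- The operator $G^{(2)}$ gives $\varepsilon^2(\kappa^{1/2}+\varepsilon^4\kappa)\varpi$, and $\mathfrak a-1$ gives $\varepsilon^2|k|^{1/4}|k'|^{1/4}\varpi$.
- The term $\nabla\cdot W$ and the commutators of the transport with $\Lambda^{\pm1/2}$ give $\varepsilon^2\varpi$. This uses $|k'|\,|(\Lambda(k)/\Lambda(k'))^{1/2}-1|\le C|j|$, which follows by treating $|j|\le|k'|/2$ and its complement separately.
- The commutator of $W\cdot\nabla$ with $w$ is controlled by $|k'|\,|w(k)/w(k')-1|\le\sigma|j|e^{|j|}b(k')$, a consequence of (11).

By Schur's test and an integration by parts, $\mathcal K$ and $W\cdot\nabla$ add at most $C\varepsilon^2\sigma\mathcal D$ to the derivative of $\frac12\|u\|_2^2$.

The only term of order $\varepsilon$ is the one containing $H$. Put $u^\pm=u_1\pm iu_2$, which oscillate freely as $e^{\mp i\Lambda t}$. Since $H$ is Hermitian,

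$$
\langle u_1,wHw^{-1}u_2\rangle=\mathrm{Re}\sum_{\iota,\iota'=\pm}\sum_{k,k'}\overline{\hat u^\iota(k)}\,S^{\iota\iota'}(k,k')\,\hat u^{\iota'}(k'),
$$

where, with $h=\sigma[b(k)-b(k')]$,

$$
S^{\iota\iota'}=\frac{\iota'}{4i}H\,e^{h}\quad(\iota\ne\iota'),\qquad S^{\iota\iota}=\frac{\iota}{4i}H\sinh h . \tag{13}
$$

If $\iota\ne\iota'$ and $\kappa>\varepsilon^{-4}$, or if $\iota=\iota'$ and $\kappa>\varepsilon^{-2}$, then $|S|\le C\varepsilon\sigma b(k')|\hat\eta_1(j)|$. These regions contribute at most $C\varepsilon^2\sigma\mathcal D$.

In the remaining regions $\Lambda=|k|^{1/2}$. Split $\eta_1=\eta^++\eta^-$, with $\eta^-=\overline{\eta^+}$. The term containing $\eta^{\iota''}$ oscillates with the frequency

$$
\Phi=\iota|k|^{1/2}-\iota'|k'|^{1/2}-\iota''|j|^{1/2}.
$$

For $x\le y$ one has $\sqrt x+\sqrt y-\sqrt{x+y}\ge(2-\sqrt2)\sqrt x$. Applied to the triangle with sides $|k|,|k'|,|j|$, this gives $|\Phi|\ge\min(\kappa,1)^{1/2}/C$. If $\iota\ne\iota'$, then also $|\Phi|\ge2\sqrt\kappa-\sqrt2$, and hence $|\Phi|\ge\sqrt\kappa/C$. The corresponding part of $S$ is at most $C\sqrt\kappa\,|\hat\eta^{\iota''}|$ for $\iota\neq\iota'$. By (11) it is at most $C\sigma\min(\kappa,1)^{1/2}|\hat\eta^{\iota''}|$ for $\iota=\iota'$. In both cases

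$$
|S/\Phi|\le C\sigma|\hat\eta^{\iota''}(j)|,\qquad |\partial_\sigma S/\Phi|\le C|\hat\eta^{\iota''}(j)| . \tag{14}
$$

Let $\mathcal Y$ be the real quadratic form obtained by replacing each such $S$ by $iS/\Phi$. Then $|\mathcal Y|\le C\varepsilon\sigma\|u\|_2^2$, and the free oscillations in $d\mathcal Y/dt$ cancel the remaining $S$ terms exactly.

The error in the equation for $\eta^+$ adds $C\varepsilon^2\sigma\|u\|_2^2$ to $d\mathcal Y/dt$, and the variation of $\sigma$ adds $CC_*\varepsilon^3\sigma\|u\|_2^2$. The other linear terms of (12) have kernels at most $C(\varepsilon+C_*\varepsilon^2\sigma)b\varpi$, because $\varepsilon|k|\le b$. They add $C\varepsilon\sigma(\varepsilon+C_*\varepsilon^2\sigma)\mathcal D$. The total is at most $C\varepsilon^2\sigma\mathcal D$ once $C_*\varepsilon\sigma_0\le1$.

It remains to bound $\mathcal R$, under the provisional assumption $\|u\|_2\le\varepsilon^{12}$. In the new coordinates the right side of (1), apart from $-\tilde\eta$, is a power series in $(\nabla\mathbf d,\mathbf d_t,\nabla\tilde\eta,\nabla\tilde\psi)$. By (6) its symbols grow at most geometrically with the degree. The part of $R$ of degree $n\ge2$ in $e=(\rho,\varphi)$ therefore has Fourier coefficients bounded by

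$$
C^n\sum_{j+k_1+\dots+k_n=k}\varpi(j)\prod_i\langle k_i\rangle|\hat e(k_i)| .
$$

Let $k_1$ be the largest of the $k_i$. Concavity of the square root gives

$$
\langle k\rangle^{-1/2}w(k)\le\langle j\rangle e^{|j|}\,\langle k_1\rangle^{-1/2}w(k_1)\prod_{i\ge2}\langle k_i\rangle^{1/2}e^{-\sqrt{|k_i|}/2}\,w(k_i).
$$

We estimate the first error factor in $\ell^2$ and the others in $\ell^1$. By the Cauchy–Schwarz inequality, each of the latter costs at most $C(\lambda\mu)^{-1/2}\|we\|_2\le C\varepsilon^{-4}\|u\|_2\le C\varepsilon^8$. Summing over $n$ and restoring the powers of $\Lambda$, we get

$$
\|\langle k\rangle^{-1/2}\mathcal R\|_2\le C\varepsilon^4\|\langle k\rangle^{1/2}u\|_2 . \tag{15}
$$

Since $\varepsilon\langle k\rangle\le b$, this adds at most $C\varepsilon^3\mathcal D$ to the derivative of $\mathcal E=\frac12\|u\|_2^2+\mathcal Y$. Altogether,

$$
\dot{\mathcal E}\le(C-C_*)\varepsilon^2\sigma\mathcal D+C'\varepsilon^3\mathcal D+C'\varepsilon^{18}\|u\|_2 . \tag{16}
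$$

Choose $C_*=C+2$, and then take $\varepsilon$ small. As $\mathcal D\ge\|u\|_2^2$, we find $\dot{\mathcal E}\le C'\varepsilon^{34}$. Starting from $u=0$, this gives $\|u\|_2\le C'\varepsilon^{16}$ up to $t=T/\varepsilon^2$, which improves the provisional assumption.

These estimates hold unchanged for the ordinary differential equations obtained by projecting (12) onto $|k|\le N$. Their solutions exist on the whole interval and are bounded in every Sobolev norm, uniformly in $N$. A subsequence converges to a smooth solution of (8). Its errors are at most $C'\varepsilon^{12}$ in $C^2$, in either set of coordinates. Passing to the Wiener norm costs $C(\lambda\mu)^{-1/2}\le C\varepsilon^{-2}$. ∎

To prove Theorem 1, we construct $U_a$ by a multiple-scale expansion. Let $X=\lambda(x-C_xt)$ and $Y=\mu y$. Let $\mathcal S$ be the algebra of $\varepsilon$-dependent periodic functions $f(t,X,Y)$ with

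$$
\sum_\nu\langle\nu\rangle^j|\partial_t^i\hat f_\nu|\le C_{ij}\,\mu^i\qquad\text{for all }i,j .
$$

The linear flow of (2) preserves each weighted Wiener norm, and the cubic terms are bounded by $C\varepsilon^2C_0^2$ times that norm. Gronwall's inequality and Eq. (2) then show that $A,B\in\mathcal S$.

A *profile* is a real finite sum $\sum U_{mn}e^{i(m\vartheta_A+n\vartheta_B)}$ with coefficients in $\mathcal S$, in which $\eta_{00}$ has zero average. A *source* is a profile with $\eta_{00}\in|D|\mathcal S$. Expand $F=\sum F_n$ by degree. By (6), each $F_n$ maps profiles to sources. So does $\mathcal L=\partial_t-F_1$, because a nonzero envelope wavevector has length at least $\max(\lambda|\nu_1|,\mu/C)$.

Put $p=m+n$ and $l=m-n$. On the harmonic $(m,n)\ne(0,0)$, the operator $\mathcal L$ equals a constant matrix up to terms of order $\varepsilon$. The determinant of that matrix is $|mk_A+nk_B|-p^2$. It vanishes, and we call the harmonic resonant, exactly when $p\neq0$ and

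$$
|l|=|p|\,(p^2-c^2)^{1/2}/s . \tag{17}
$$

The case $|p|=1$ gives the carriers and their conjugates. Any other solution makes $s^2=p^2(p^2-1)/(l^2-p^2)$ rational, so it occurs only when $\mu$ is comparable to $\varepsilon$. We need three facts.

1. The sum of two resonant harmonics is not resonant, by strict subadditivity of $|k|^{1/2}$.
2. Resonant harmonics other than the carriers have $|l|\ge p^2\ge4$, so products of three carriers do not contain them.
3. Multiplication by two carriers does not connect such a harmonic with a different resonant one. Indeed, it changes $p$ and $l$ by $0$ or $\pm2$. But $|l|/p^2$ in (17) is at least one and nondecreasing, so changing $|p|$ by two changes $|l|$ by at least eight.

On a resonant harmonic, $\mathcal L$ is diagonal in the variables $\eta\pm i|k|^{1/2}\psi$, where $k$ is the full wavevector. We may replace $|k|$ there by $\max(|k|,\frac12)$, at a cost smaller than every power of $\varepsilon$. Let $\Pi$ project onto the component whose sign is that of $p$, and let $\Pi=0$ on all other harmonics.

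On the range of $1-\Pi$ we can invert $\mathcal L$ with relative error of order $\varepsilon$. For nonzero harmonics we invert the constant part. For a mean source $(f_1,f_2)$ we take $\eta$ to be $f_2$ minus its average, and $\psi=|D|^{-1}(D_t\eta-f_1)$, where $D_t=\partial_t-C_x\lambda\partial_X$. The only error is $D_t\psi$, which has order $\varepsilon$. A finite Neumann series now gives a map $K$ from sources to profiles with $\mathcal LKf-f$ of order $\varepsilon^{20}$.

Given a profile $a=\Pi a$, apply the map $v\mapsto K(1-\Pi)\sum_{n=2}^{20}F_n(\varepsilon a+v)$ twenty times, starting from $v=0$. Each step gains a power of $\varepsilon$. The result $v(a)$ has order $\varepsilon^2$, and $\varepsilon a+v(a)$ solves the $1-\Pi$ part of (1) to order $\varepsilon^{20}$. By fact 1, the $\Pi$ part takes the form

$$
\mathcal La=\varepsilon^2\mathcal N(a)+\varepsilon^3\mathcal M(a). \tag{18}
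$$

Here $\mathcal M$ is a polynomial map that preserves profiles, and $\mathcal N$ is a cubic polynomial with constant coefficients. We obtain $\mathcal N$ by setting $\nu=0$ in the locally Lipschitz symbols of [12]

$$
\begin{aligned}
F_2&=\Big(-\nabla\cdot(\eta\nabla\psi)-|D|\eta|D|\psi,\ \ \tfrac12(|D|\psi)^2-\tfrac12|\nabla\psi|^2\Big),\\
F_3&=\Big(\big[|D|\eta|D|\eta|D|-\tfrac12|D|^2\eta^2|D|-\tfrac12|D|\eta^2|D|^2\big]\psi,\ \ -(|D|\psi)\big[\eta\Delta\psi+|D|\eta|D|\psi\big]\Big).
\end{aligned}
$$

The mean harmonic does not contribute to $\mathcal N$. The nonlinearity depends only on gradients, and the gradient of that harmonic carries an extra factor $\varepsilon$.

For carrier amplitudes $\eta_{A,B}$ we have $\psi_{A,B}=-i\eta_{A,B}$. With $\varsigma=2c(2c-1)/(2-c)$, the sum and difference harmonics of $(\eta,\psi)$ are

$$
(2\varsigma-2c^2,\,-i\varsigma)\,\eta_A\eta_B\qquad\text{and}\qquad(2s^2,\,0)\,\eta_A\bar\eta_B .
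$$

The coefficients of $\eta_A|\eta_B|^2$ in the two equations are then

$$
i\big[2c(1-3c)\varsigma+4c^4+4s^4+2-4c\big]\qquad\text{and}\qquad 2c(1-c)\varsigma+2-4c .
$$

The first plus $i$ times the second equals $-16i\zeta$, with $\zeta$ given by (3). Since $\eta_A=\varepsilon A/2$ and $\eta_B=\varepsilon B/2$, this is the cross term of (2). The self-interaction is half of its value at $\theta=0$, which gives $\xi=1/2$. The linear terms of (2) are the second-order Taylor expansion of $|k|^{1/2}$. By fact 2, the profile $a_0$ with carrier amplitudes $A,B$ therefore solves (18) up to order $\varepsilon^3$.

Now put $a=\sum_{j=0}^{20}\varepsilon^ja_j$. Each correction solves

$$
\mathcal La_j=\varepsilon^2\mathcal N'(a_0)a_j+\varepsilon^2g_j,\qquad a_j(0)=0,
$$

where the profile $g_j$ depends only on earlier terms. By fact 3, only finitely many harmonics are involved. On each of them $\mathcal L$ is $\partial_t$ plus an imaginary multiplier of size at most $C\mu\langle\nu\rangle^2$. Gronwall's inequality in the weighted Wiener norms, together with the equation itself, shows that $a_j$ is a profile.

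Finally, truncate all envelopes of $\varepsilon a+v(a)$ to $|\nu|\le\varepsilon^{-1/2}$. The change is smaller than every power of $\varepsilon$. The resulting $U_a$ has a bounded spectrum, so its Wiener bounds imply the exponentially weighted ones, and (6) controls the terms $F_n$ with $n>20$. Thus (7) holds with $\eta^+$ the truncation of $\varepsilon E/2$, and the Proposition proves Theorem 1. ∎

We turn to the large waves. They are built from higher-order Akhmediev breathers, whose peak heights are known to add [17]. We recall the construction because we also need its decay rate.

**Lemma.** *For any $Q_0>1$ and $0<\gamma_0<2$, the equation $iq_t+q_{xx}+2(|q|^2-1)q=0$ has a smooth $x$-periodic solution with the following properties. The mean of $|q|^2$ is one, $|q(0,0)|\ge Q_0$, and $q-1$ and all its derivatives are $O(e^{\gamma_0t})$ as $t\to-\infty$.*

*Proof.* At the spectral parameter $iv$, the Lax pair of $q=1$ has the solution

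$$
\phi=e^{(x+2ivt)\mathsf U}\begin{pmatrix}1\\1\end{pmatrix},\qquad \mathsf U=\begin{pmatrix}v&1\\-1&-v\end{pmatrix}.
$$

The Darboux transformation [17] with an eigenfunction $\phi=(f,g)$ at $iv$ produces a new solution. It also maps an eigenfunction $\phi'$ at $iv'$ to an eigenfunction for that solution:

$$
q\mapsto q+\frac{4vf\bar g}{|\phi|^2},\qquad \phi'\mapsto\Big(v'+v-2v\frac{\phi\phi^\dagger}{|\phi|^2}\Big)\phi' . \tag{19}
$$

It adds $\partial_x^2\ln|\phi|^2$ to $|q|^2$.

Apply (19) successively with $v_j=(1-K_j^2)^{1/2}$, where $K_1,\dots,K_n$ are distinct rationals near $1/\sqrt2$. The matrices in (19) are invertible, so no eigenfunction vanishes. At the origin all eigenfunctions remain parallel to $(1,1)$, and hence $q(0,0)=1+2\sum v_j$. This exceeds $Q_0$ for large $n$.

Up to a scalar factor, the $j$th initial eigenfunction is $e_j^++z_je_j^-$, where $e_j^\pm$ are independent eigenvectors of $\mathsf U$ and $z_j=e^{-2iK_jx+4v_jK_jt}$. Thus $q$ is a real-analytic function of $(z_1,\dots,z_n)\in\mathbb C^n$. It is periodic in $x$ and tends to a constant at the rate $\min4v_jK_j$, which can be made as close to 2 as we wish. The mean of $|q|^2$ stays equal to one, so a constant phase factor makes the limit equal to one. ∎

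We now prove Theorem 2, writing $\tau=\varepsilon^2t$. Suppose that a bounded approximate solution of (2) leaves a residual of Wiener norm at most $\delta_1\varepsilon^2$, with $\delta_1$ small. By Gronwall's inequality, the exact solution with the same data stays within $C\delta_1$ of it on a fixed interval of $\tau$. Theorem 1 then applies. In particular, a given envelope period can be fitted to the lattice by rescaling lengths by a factor $1+O(\varepsilon)$, since this gives $\delta_1=O(\varepsilon)$.

First take modulations along the bisector. With $X'=\varepsilon(x-C_xt)$ and $A=B=e^{-i(\xi+2\zeta)\tau}P(\tau,X')$, Eq. (2) reduces to

$$
iP_\tau+\alpha P_{X'X'}=(\xi+2\zeta)(|P|^2-1)P . \tag{20}
$$

For $\theta<\theta_1$ we have $\alpha<0$ and $c^2>2/3$, so $\zeta>0$ by (3). In this case, and in case (c), $\alpha(\xi+2\zeta)<0$. Equation (20) is then solved by $q\big(\Gamma\tau/2,\sqrt{\Gamma/2|\alpha|}\,X'\big)$ or its conjugate, with $\Gamma=|\xi+2\zeta|$.

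For the other angles, modulate along $k_A$. Put $X'=\varepsilon(k_A\cdot\mathbf r-t/2)$ and

$$
(A,B)=e^{-i(\xi+2\zeta)\tau}(P,\,1+\varepsilon B_1),\qquad iP_\tau-\tfrac18P_{X'X'}=\xi(|P|^2-1)P .
$$

The equation for $P$ is again focusing, now with $\Gamma=\xi$. Choose $B_1$ with zero mean so that $-is^2\partial_{X'}B_1=2\zeta(|P|^2-1)$. This is possible because $|P|^2$ has mean one, and the residual in (2) is then $O(\varepsilon^3)$. Such averaging of a coupling between trains with different group velocities is known from Ref. [18]. The two directions of modulation, and their linear growth rates, are those of the classes Ia and Ib of Refs. [4,5].

In either case, fix $\Gamma'<\Gamma''<\Gamma$. The Lemma with $Q_0=2M+2$ gives a solution $P$ that peaks at $\tau=0$ and satisfies $\|P-1\|\le Ce^{\Gamma''\tau}$ for $\tau\le0$. Start it at $\tau=-T_0$, where $T_0=\ln(1/\delta)/\Gamma'$. For small $\delta$ and $\varepsilon$, the resulting solution of (1) is $\delta$-close.

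At $t=T_0/\varepsilon^2$ we have $|E|\ge2M+1-o(1)$ at some point. Going back in time by at most $2\pi$ aligns the carrier phase, and it changes the envelopes by only $O(\varepsilon)$. Equation (5) then gives $\eta\ge2M\varepsilon$.

To confine the event to strips, use $P(\tau-T_0-T_0\,g(Y),X')$ in the first construction. Here $g$ is smooth and periodic, with $0\le g\le1$, $g(0)=0$, and $g=1$ outside a short interval. The initial deviation is at most $C(1+T_0)^2e^{-\Gamma''T_0}$, which is still much less than $\delta$. Taking $\mu$ to be a small multiple of $\varepsilon^2$ makes $\delta_1$ as small as we wish. Where $g=1$, the envelopes at $\tau=T_0$ are close to $P(-T_0)$ up to a phase. This completes (a).

For (b), write $(A,B)=e^{-i(\xi+2\zeta)\tau}(1+A',1+B')$ and form the vectors

$$
\mathbf v_\nu=\big(\hat A'_\nu,\ \hat B'_\nu,\ \overline{\hat A'_{-\nu}},\ \overline{\hat B'_{-\nu}}\big).
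$$

Whatever the modulation wavevector, the Hermitian part of the linearized generator is

$$
\begin{pmatrix}0&-i\mathsf M\\ i\mathsf M&0\end{pmatrix},\qquad \mathsf M=\begin{pmatrix}\xi&2\zeta\\2\zeta&\xi\end{pmatrix}.
$$

Its norm is $\xi+2|\zeta|=\Gamma$. Hence $\mathsf n=\sum|\mathbf v_\nu|$ obeys $d\mathsf n/d\tau\le\Gamma\mathsf n+C\mathsf n^2$ while $\mathsf n\le1$, and $\mathsf n(0)\le2\delta$. It follows that $\mathsf n\le4\delta e^{\Gamma\tau}$ as long as $\delta e^{\Gamma\tau}$ is below a small constant. Together with (5), this proves (b).

For the last claim in (c), put $B=0$. Since $\alpha>0$, the envelope $A$ obeys the defocusing equation. That equation conserves the integral of $\alpha|A_{X'}|^2+\frac\xi2(|A|^2-1)^2$ over a period, which is initially $O(\delta^2)$. Thus $A$ stays bounded in $H^1$, and hence in the Wiener norm, and $|A|-1=O(\delta)$ for all times. Theorem 1 completes the proof. ∎

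For the angle $\theta=\pi/8$ simulated in Ref. [3], Eq. (3) gives $\zeta\approx0.309$ and $\Gamma\approx2.24\,\xi$. In dimensional units, with carrier frequency $\omega$, the shortest formation time is thus about $0.89\ln(1/\delta)/(\omega\varepsilon^2)$. The growth rate of either train alone would give $2\ln(1/\delta)/(\omega\varepsilon^2)$.

Our results have definite limits. The amplification $M$ and the seed size $\delta$ are fixed before $\varepsilon$, so the waves keep a small slope, and we claim nothing quantitative at the steepness $0.1$ used in Ref. [3]. The initial data include the bound harmonics of the expansion. The optimality in (b) refers to the smooth periodic modulations of Theorem 1.

In conclusion, the two-dimensional CNLS equations describe exact solutions of the deep-water Euler equations through the nonlinear stage of the modulational instability, at every crossing angle. Weak modulations of a crossing sea can produce crests of arbitrarily large relative height. Below $35.3^\circ$ the shortest formation time is set by $\xi+2\zeta$. Above about $68^\circ$ the coupling produces such crests from a modulation that would remain small in either train alone.
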